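\documentclass[11pt]{article}
\usepackage[top=1in,bottom=1in,left=1.2in,right=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pd}{\partial}
\newcommand{\nb}{\nabla}
\newcommand{\Si}{\Sigma}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ka}{\kappa}
\newcommand{\vr}{\varrho}
\newcommand{\Up}{\Upsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\K}{\mathsf{K}}
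\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{Navier--Stokes flows induced by localized white noise\\ on the boundary of the half-space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Navier--Stokes equations in the half-space of dimension two or three when the tangential velocity of the wall is a white noise in time. The problem is critical for the scaling, and the Stokes flow is not integrable near the wall. For noise of small intensity, we prove that the solutions with mollified data converge locally in time, provided that an explicit, logarithmically divergent slip is added to the boundary condition. Without this slip, a noise of vanishing amplitude can drive a nonzero deterministic flow. We also prove global well-posedness in two dimensions for fractional noise of any intensity and any Hurst index $H>1/2$; the range known before was $H>3/4$. Our profile is built by iterating the mechanism of Kang, Lai, Lai and Tsai, by which a flux that is rough in time creates a singular layer on the whole wall.
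\end{abstract}

\tableofcontents

\section{Introduction}

Let $n\in\{2,3\}$. We write $x=(x',y)\in\R^n_+=\R^{n-1}\times(0,\infty)$, $\Si=\pd\R^n_+$, and $u=(u',u_n)$ for vector fields. We consider the Navier--Stokes equations
\begin{equation}\label{NS}
\pd_tu-\Delta u+u\cdot\nb u+\nb p=0,\qquad \dv u=0,\qquad u(0)=u_0,
\end{equation}
in $\R^n_+$, with the boundary condition
\begin{equation}\label{BC}
u'=\sum_{k=1}^d g_k(x')\dot B_k(t),\qquad u_n=0\qquad\text{on }\Si .
\end{equation}
Here $g_k\in C_c^\infty(\Si;\R^{n-1})$, and $B_1,\dots,B_d$ are independent Brownian motions, extended by zero to $t<0$.

Parabolic equations with white noise boundary data were studied by Da Prato and Zabczyk \cite{DZ}, who showed that in the Dirichlet case even the heat equation has no $L^2$-valued solution. Later work uses weights vanishing at the boundary; see Al\`os--Bonaccorsi \cite{AB} and Goldys--Peszat \cite{GP}. For the Navier--Stokes equations, Agresti and Luongo \cite{AL} treated white noise in the tangential \emph{stress}, and Fan, Jolly and Pakzad \cite{FJP} a wall velocity given by an Ornstein--Uhlenbeck process. The closest result is that of Agresti, Blessing and Luongo \cite{ABL}. They proved global well-posedness in a two-dimensional channel when the wall velocity is a fractional noise of Hurst index $H>3/4$. To our knowledge the range $H\le3/4$, and in particular white noise ($H=1/2$), has remained open.

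There are three obstacles. First, the Stokes flow has size $y^{2H-2}$ near the wall, so $u\otimes u$ is not integrable for $H\le 3/4$. Second, the law of $\dot B$ is invariant under the scaling $u\mapsto r u(rx,r^2t)$, so that \eqref{NS}--\eqref{BC} is critical. Third, the pressure carries the roughness in time into the whole fluid.

The third effect is the subject of the paper of Kang, Lai, Lai and Tsai \cite{KLLT}, which develops an example of Kang \cite{Kang}. A localized flux that is rough in time generates a harmonic field, this field slides along the wall, and the no-slip condition turns its roughness into a singular layer. In \cite{KLLT} the resulting Stokes flow is estimated pointwise, and a Navier--Stokes flow is obtained from it by adding a more regular remainder. We follow this plan. The layer on a noisy wall expels a flux which is half a time derivative smoother than the noise. This flux creates a new layer as in \cite{KLLT}, the new layer expels a still smoother flux, and a few rounds give an explicit profile.

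To state the results, fix $0\le\rho\in C_c^\infty(0,1)$ with $\int\rho=1$. Let $\rho_\e=\e^{-1}\rho(\cdot/\e)$, $B^\e=\rho_\e*B$, $\Theta_\e=\rho_\e*\one_{t>0}$ and $K(t)=(\pi t)^{-1/2}\one_{t>0}$. Set
\[
c_\e=\int_0^1(\rho_\e*K)^2dt=\frac1\pi\log\frac1\e+O(1),\qquad
G=\sum_k\Big(\frac12\,g_k\cdot\nb'g_k+(\dv g_k)\,g_k\Big),
\]
and consider the smooth boundary data
\begin{equation}\label{BCe}
u'=\sum_k g_k\dot B^\e_k+c_\e\Theta_\e G,\qquad u_n=0\qquad\text{on }\Si.
\end{equation}
Let $b_k$ be the decaying harmonic gradient with normal component $-\dv g_k$ on $\Si$, and put
\[
\la_k=K*\dot B_k,\qquad Y=\sum_k\la_kb_k,\qquad Y^\e=\rho_\e*Y,\qquad
\sigma=\sum_k\|g_k\|_{L^\infty}.
\]
Each $\la_k$ is a log-correlated Gaussian distribution in time.

Our first main result is the following.

\begin{thm}\label{th1}
There is an absolute constant $\sigma_*>0$ with the following property. Let $\sigma\le\sigma_*$, and let $u_0\in H^\infty(\R^n_+)$ be solenoidal and vanish on $\Si$. Let $u^\e$ be the strong solution of \eqref{NS}, \eqref{BCe}. Then there are a random time $T>0$ and a random field $v$, neither depending on $\rho$, such that the probability that $u^\e$ exists on $[0,T]$ tends to $1$, and for every $y_0>0$
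\begin{equation}\label{conv}
u^\e-Y^\e\to v\quad\text{in }L^2\big(0,T;H^1(\{y>y_0\})\big),\quad\text{in probability.}
\end{equation}
The limit $u=Y+v$ is the sum of an explicit profile and a remainder in $L^2(0,T;H^1_0(\R^n_+))$. It solves the Navier--Stokes equations in the sense that $\dv v=0$ and
\begin{equation}\label{limit}
\pd_tv-\Delta v+\dv(v\otimes v+v\otimes Y+Y\otimes v)+\nb p=0\quad\text{in }\mathcal D'((0,T)\times\R^n_+).
\end{equation}
\end{thm}

\emph{Comments on Theorem \ref{th1}.}
\begin{enumerate}
\item The products $v\otimes Y$ are well defined, since $v$ has positive regularity in time. The term $Y\cdot\nb Y$ is a gradient and is part of the pressure.
\item The field $Y$ is harmonic, so it reaches points arbitrarily far from the support of the noise. This is the nonlocal effect of \cite{KLLT}, for a flux that is no longer a function of time.
\item With viscosity $\nu$ the hypothesis reads $\sigma\le\sigma_*\sqrt\nu$. It bounds the Reynolds number of the layer, which is the same at all scales. No smallness is required of $u_0$ or of the derivatives of $g_k$.
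\item The theorem does not cover large $\sigma$, and it is local in time even when $n=2$. We do not know whether either restriction can be removed.
\end{enumerate}

The next statement shows that the term $c_\e G$ has a real effect on the flow.

\begin{prop}\label{th2}
Let $g_k$ be arbitrary and $u_0$ as in Theorem \ref{th1}. Let $u^\e$ be the strong solution of \eqref{NS} with boundary value $(c_\e^{-1/2}\sum_kg_k\dot B^\e_k,0)$. There is a deterministic $T>0$ such that $u^\e$ exists on $[0,T]$ with probability tending to $1$. It converges in probability, in $\mathcal D'((0,T)\times\R^n_+)$, to the solution of \eqref{NS} with the steady boundary value $(-G,0)$.
\end{prop}

\emph{Comments on Proposition \ref{th2}.}
\begin{enumerate}
\item The boundary data tend to zero as distributions. For $n=2$ we have $G=\frac34\pd_{1}\sum_kg_k^2$, which vanishes identically only if all $g_k$ do.
\item The slip $-G$ is a form of Rayleigh's steady streaming \cite{Ray}. Each octave of frequencies in the noise contributes the same amount, which explains the logarithm. Renormalization of a boundary condition was found for other equations by Gerencs\'er and Hairer \cite{GH}. Oscillating wall layers have recently been used to control \eqref{NS}; see \cite{HLZZ,LLWZ}.
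\end{enumerate}

Our last result treats all smoother signals. It is deterministic, and applies pathwise to fractional Brownian motions of index greater than $1/2$.

\begin{thm}\label{th3}
Let $n=2$, $H>1/2$, $B\in C^H_{\rm loc}(\R;\R^d)$ with $B=0$ for $t\le0$, and let $g_k$ be arbitrary. Let $u_0\in L^2$ be solenoidal with zero normal trace. Let $u^\e$ be the Leray solution of \eqref{NS} with boundary value $(\sum_kg_k\dot B_k^\e,0)$. There are explicit profiles $U^\e$, $U$, independent of $u_0$, such that for every $T<\infty$ we have $U^\e\to U$ locally uniformly in $[0,T]\times\R^2_+$ and
\[
u^\e-U^\e\to w\quad\text{in }C([0,T];L^2)\cap L^2(0,T;H^1_0).
\]
Moreover, $w$ is the only field in this space for which $U+w$ solves \eqref{NS}.
\end{thm}

\emph{Comments on Theorem \ref{th3}.}
\begin{enumerate}
\item No counterterm and no smallness are needed. Proposition \ref{th2} shows that the continuous dependence on the signal breaks down for Brownian regularity.
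\item Compared with \cite{ABL}, the range $H>3/4$ is extended to $H>1/2$. On the other hand, our noise is smooth in $x'$ and has finitely many modes, which is not assumed in \cite{ABL}.
\end{enumerate}

Two points of the proof go beyond \cite{KLLT}. The first is that the self-interaction of the layer can be integrated in closed form. The only divergence is then the square of the flux $\la$, and we remove it by a Wick product, as Da Prato and Debussche \cite{DD} do for interior noise. The second concerns the linearization about the layer. Its shear is of size $y^{-2}$ on average, which is critical for Hardy's inequality, and the supremum of $y^2$ times the shear is infinite. We show by Gaussian concentration that the large excursions cost only a small fraction of a tangential derivative. All other terms gain more than that.

The paper is arranged as follows. Section \ref{S2} collects estimates for caloric functions and sets up the function spaces. Section \ref{S3} constructs the profile. Section \ref{S4} solves the equation for the remainder and proves the three results. Appendix A (\S\ref{S5}) contains the probabilistic estimates.

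\section{Preliminaries}\label{S2}

Fix a small $\eta>0$. A \emph{signal} is a function or distribution on $(-\infty,2]$ that vanishes for $t\le0$. For $-1<\gamma<0$, the space $C^\gamma$ consists of the derivatives of signals in $C^{1+\gamma}$. The half integral $Ih=K*h$ maps $C^\gamma$ to $C^{\gamma+1/2}$ when neither exponent is an integer, and $I^2h=\int_0^th$. We write
\[
\vr=\min(y,1),\qquad \Box=\pd_t-\pd_y^2,\qquad \bar f(t,y)=\int_y^\infty f(t,y')\,dy'.
\]
The caloric extension of a signal is $P[h]=P(\cdot,y)*h$, where
\[
P(t,y)=\frac{y}{2\sqrt\pi\,t^{3/2}}e^{-y^2/4t}\,\one_{t>0},\qquad \widehat P(\tau,y)=e^{-y\sqrt{i\tau}} .
\]
Thus $\Box P[h]=0$, $P[h]|_{y=0}=h$ and $\overline{P[h]}=P[Ih]$.

\begin{lem}\label{cal}
If $0<|\gamma|<1$ and $2i+j>2\gamma$, then for $t\le2$
\[
|\pd_t^i\pd_y^jP[h](t,y)|\le C\|h\|_{C^\gamma}\,\vr^{2\gamma-2i-j}e^{-y}.
\]
\end{lem}

\begin{proof}
Let $\gamma>0$. The kernel $\pd_t^i\pd_y^jP$ has mean zero in $t$. Since $P(t,y)=y^{-2}P(t/y^2,1)$,
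\begin{equation}\label{mom}
\int_0^\infty|\pd_t^i\pd_y^jP|\,t^{\gamma}dt=Cy^{2\gamma-2i-j}
\end{equation}
whenever the integral converges, and it does in our range. For $y\ge1$ use that the kernel is $O(e^{-y})$ on $t\le2$. For $\gamma<0$ apply the result to the primitive of $h$.
\end{proof}

Let $H^s=H^s(\Si)$. We write $F\in\cO(\alpha)$ if, for every $s$,
\[
y\mapsto\vr^{\alpha+M\eta}\|F(\cdot,\cdot,y)\|_{C^{2\eta}([-2,2];H^s)}\quad\text{is in }L^2\cap L^\infty(0,\infty).
\]
For functions of $(t,y)$ alone we drop $H^s$ and require decay like $e^{-y}$. Here $M$ is an absolute constant, which may increase finitely many times. We then fix $\eta$ so that $M\eta\le1/16$. Clearly $\cO(\alpha)\cO(\alpha')\subset\cO(\alpha+\alpha')$. By Lemma \ref{cal} and interpolation in time,
\begin{equation}\label{PO}
h\in C^{-\eta}\quad\Longrightarrow\quad\pd_y^jP[h]\in\cO(j)\quad(j\ge0).
\end{equation}

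We next define the spaces for the remainder. Let $\|\cdot\|_s$ be the norm of $L^2(\R_t\times\R_{+,y};H^s)$. For a parameter $\ka\ge1$, define the Fourier multipliers in $(t,x')$
\[
\M_0=(\ka+|\xi|^2)^{1/2},\qquad \M=(\ka+|\tau|+|\xi|^2)^{1/2}.
\]
Let $X^s$ and $E^s$ be the spaces of solenoidal fields on $\R\times\R^n_+$ that vanish on $\Si$, with norms
\[
\|v\|_{X^s}^2=\|\pd_yv\|_s^2+\|\M_0v\|_s^2,\qquad \|v\|_{E^s}^2=\|\pd_yv\|_s^2+\|\M v\|_s^2 .
\]
We denote by $X^s_*\subset E^s_*$ the duals of $X^{-s}$ and $E^{-s}$. Equations in these duals hold modulo gradients. The use of half a time derivative in such a norm goes back to Kaplan \cite{Kap}.

The inequalities of Hardy and H\"older in $y$, applied for each $(\tau,\xi)$, give for $0\le\theta\le1$
\begin{equation}\label{hardy}
\|\vr^{-\theta}v\|_s\le C\|\M_0^{\theta-1}v\|_{X^s},\qquad
\|\vr^{-\theta}v\|_s\le C\|\M^{\theta-1}v\|_{E^s}.
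\end{equation}
Likewise, the inequality $\sup|f|^2\le2\|f\|_{L^2}\|f'\|_{L^2}$ gives
\begin{equation}\label{trace}
\sup_y\|\M^{1/2}v(y)\|_{L^2_tH^s}\le C\|v\|_{E^s}.
\end{equation}

\begin{lem}\label{stokes}
For $f\in E^s_*$ there is a unique $v\in E^s$ with $(\pd_t+\ka-\Delta)v=f$. It satisfies $\|v\|_{E^s}\le C\|f\|_{E^s_*}$, with $C$ absolute. If $f=0$ for $t<0$, then $v=0$ for $t<0$.
\end{lem}

\begin{proof}
After the Fourier transform in $(t,x')$, the quadratic form of the operator is
\[
(i\tau+\ka+|\xi|^2)\|\hat v\|^2_{L^2_y}+\|\pd_y\hat v\|^2_{L^2_y}.
\]
Its modulus is comparable to $\M^2\|\hat v\|^2+\|\pd_y\hat v\|^2$, so the Lax--Milgram lemma applies. For the last claim, convolve in time with $\rho_\e$ and use the energy inequality on $(-\infty,0)$.
\end{proof}

\section{Stokes flows and the profile}\label{S3}

In this section $B=(B_k)$ and $\chi$ are smooth deterministic signals. We build an approximate solution with boundary value
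\begin{equation}\label{BCg}
\Big(\sum_kg_k\dot B_k+\chi G,\ 0\Big).
\end{equation}
Put $\la_k=I\dot B_k$, $\La_k=IB_k=\int_0^t\la_k$, and
\[
\BB_{kl}(t,s)=\int_t^s(B_k(r)-B_k(t))\,dB_l(r),\qquad \Up_{kl}=\la_k\la_l-\delta_{kl}\chi .
\]
All estimates will depend only on the size of the \emph{lift} $\bB=(B,\BB,\Up)$ in the norm
\[
\|\bB\|=\|B\|_{C^{1/2-\eta}}+\sup_{s,t\le2}\frac{|\BB(t,s)|}{|t-s|^{1-2\eta}}+\|\Up\|_{C^{-\eta}} .
\]
In particular $\la\in C^{-\eta}$ and $\La\in C^{1-\eta}$ are controlled by $\|\bB\|$. The basic layers are
\[
\beta_k=P[B_k],\qquad \mu_k=P[\la_k]=-\pd_y\beta_k,\qquad z_k=P[\dot B_k]=-\pd_y\mu_k .
\]
By \eqref{PO} we have $\mu_k\in\cO(0)$, $z_k\in\cO(1)$ and $\pd_yz_k\in\cO(2)$.

We first turn a layer into a solenoidal field. For $F\in H^\infty(\Si;\R^{n-1})$ and $D=(-\Delta')^{1/2}$, let
\[
b_F=\nb\big(D^{-1}e^{-yD}\dv F\big),\qquad \cT F=-\nb'D^{-1}\dv F .
\]
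Then $b_F=(-\cT F,-\dv F)$ on $\Si$, $\|\pd_y^jb_F(y)\|_{H^s}\le C(1+y)^{-1}$, and $b_k=b_{g_k}$. For a smooth function $f(t,y)$ that decays in $y$ and vanishes for $t\le0$, set $m=\bar f(\cdot,0)$ and
\[
S[F,f]=(Ff,\ \bar f\dv F)+m\,b_F .
\]
The first term is a layer with normal flux $m\dv F$. The harmonic field cancels this flux, but it leaves the slip $-m\,\cT F$, which is not localized. As in \cite{KLLT}, this slip creates another layer. We therefore define
\[
W[F,f]=S[F,f]+\sum_{j=1}^3S\big[\cT^jF,P[I^{j-1}m]\big]+(I^3m)\Big((1-y)e^{-y}\cT^4F,\ -ye^{-y}\dv\cT^4F\Big).
\]

\begin{lem}\label{lift}
The field $W=W[F,f]$ is solenoidal and equals $(Ff(t,0),0)$ on $\Si$. Modulo a gradient,
\begin{equation}\label{Weq}
(\pd_t-\Delta)W=(F\,\Box f,\ \overline{\Box f}\,\dv F)-\Delta'(Ff,\ \bar f\dv F)+\cR_1 .
\end{equation}
With $W_1=W-S[F,f]$ we have $W_1,\cR_1\in\cO(0)$ and $\pd_yW_1\in\cO(1)$, with bounds depending on $f$ only through $\|m\|_{C^{-\eta}}$. The normal component of $W_1$ vanishes on $\Si$.
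\end{lem}

\begin{proof}
Each summand of $W$ is solenoidal and has zero normal trace. The tangential trace of $S[F,f]$ is $Ff(t,0)-m\cT F$. That of the $j$-th term of the sum is $(I^{j-1}m)\cT^jF-(I^jm)\cT^{j+1}F$. Hence the traces telescope.

Since $\Box\bar f=\overline{\Box f}$ and $b_F$ is a harmonic gradient, $S[F,f]$ satisfies \eqref{Weq} with $\cR_1=0$. Apply this to the three caloric terms. The bounds then follow from \eqref{PO}, $Im\in C^{1/2-\eta}$ and $\pd_tI^3m=Im$.
\end{proof}

We now integrate the two singular products that will arise in the convection term. Define
\begin{align}
q^1_{kl}&=\tfrac12\mu_k\mu_l-\tfrac12P[\Up_{kl}],\label{q1}\\
q^2_{kl}&=\La_k\pd_yz_l-\tfrac12\beta_kz_l+P\big[\pd_t(\La_k\la_l)+\tfrac12B_k\dot B_l\big]-P[\Up_{kl}].\label{q2}
\end{align}

\begin{lem}\label{corr}
We have
\begin{equation}\label{qeq}
\Box q^1_{kl}=-z_kz_l,\qquad \Box q^2_{kl}=(\la_k-\mu_k)\pd_yz_l,\qquad 2q^1_{kl}|_{y=0}=q^2_{kl}|_{y=0}=\delta_{kl}\chi .
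\end{equation}
Moreover $q^i_{kl}\in\cO(0)$ and $\pd_yq^i_{kl}\in\cO(1)$, with bounds depending only on $\|\bB\|$.
\end{lem}

\begin{proof}
If $f_1,f_2$ are caloric, then $\Box(f_1f_2)=-2\pd_yf_1\pd_yf_2$. Also $\Box(\La_k\pd_yz_l)=\la_k\pd_yz_l$. This gives the two equations. The boundary values follow from $\pd_yz_l=-P[\dot\la_l]$. The bounds for $q^1$ follow from \eqref{PO}.

The terms of \eqref{q2} are separately too large, and we must use their cancellation. Let
\[
\LL_{kl}(t,s)=\int_t^s(\La_k(r)-\La_k(t))\,d\La_l(r).
\]
Young's estimate gives $|\LL(t,s)|\le C|t-s|^{2-2\eta}$. Integrating by parts in $s$, we find
\begin{align*}
\La_k\pd_yz_l+P[\pd_t(\La_k\la_l)]&=\int\pd_t^2P(t-s,y)\,\LL_{kl}(t,s)\,ds,\\
P[B_k\dot B_l]-\beta_kz_l&=\int\pd_tP(t-s,y)\,\BB_{kl}(t,s)\,ds-(\beta_k-B_k)z_l .
\end{align*}
For $j=0,1$ we have $\pd_t^i\pd_y^jP=O(t^{-i-3/2})$ as $t\to\infty$. So \eqref{mom} holds for $(i,\gamma)=(2,2-2\eta)$ and for $(i,\gamma)=(1,1-2\eta)$. Also $|\beta_k-B_k|\le\int_0^y|\mu_k|\le Cy^{1-2\eta}$. Hence
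\[
|\pd_y^jq^2_{kl}|\le Cy^{-j-4\eta}\qquad(y\le1,\ j=0,1).
\]
On the other hand, $\LL_{kl}(0,\cdot)\in C^{1-\eta}$ and $\BB_{kl}(0,\cdot)\in C^{1/2-\eta}$. So \eqref{q2} and Lemma \ref{cal} give the crude bound $\|\pd_y^jq^2_{kl}(\cdot,y)\|_{C^{1/4}}\le C\vr^{-6}e^{-y}$. Interpolating between the two bounds yields the $C^{2\eta}$ estimate.
\end{proof}

With $a_k=\dv g_k$, the profile is
\begin{equation}\label{U}
U=u_0+\sum_kW[g_k,z_k]+\sum_{k,l}\Big(W[g_k\cdot\nb'g_l,\,q^1_{kl}]+W[a_kg_l,\,q^2_{kl}]\Big).
\end{equation}
We split it as
\[
U=Z+Y+A,\qquad Z=\sum_k(g_kz_k,\ a_k\mu_k),\qquad Y=\sum_k\la_kb_k ,
\]
so that $Z+Y=\sum_kS[g_k,z_k]$.

\begin{prop}\label{profile}
Let $u_0$ be as in Theorem \ref{th1}. The field $U$ is solenoidal, equals $u_0$ for $t\le0$, and has boundary value \eqref{BCg}. We have $A\in\cO(0)$ and $\pd_yA\in\cO(1)$. Modulo a gradient,
\begin{equation}\label{res}
\pd_tU-\Delta U+U\cdot\nb U=\cR:=\cR_0+\sum_k\la_k\cR^k,\qquad \cR_0,\cR^k\in\cO(1).
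\end{equation}
On bounded sets of lifts, $Z$, $A$, $\cR_0$, $\cR^k$ are bounded and Lipschitz functions of $\bB$ in these classes.
\end{prop}

\begin{proof}
The first assertions follow from Lemmas \ref{lift} and \ref{corr}. For this note that $\bar q^i_{kl}(\cdot,0)\in C^{2\eta}$, so that $S[F,q^i_{kl}]\in\cO(0)$. Since $A$ is solenoidal and $A_n=0$ on $\Si$, we also have $A_n\in\cO(-1)$.

Call a term \emph{harmless} if it is a gradient or lies in $\cO(1)+\sum_k\la_k\cO(1)$. By \eqref{qeq},
\[
\overline{\Box q^1_{kl}}=-\overline{z_kz_l}\in\cO(1),\qquad
\overline{\Box q^2_{kl}}=-\la_kz_l-\overline{\mu_k\pd_yz_l}\in\la_k\cO(1)+\cO(1).
\]
Hence by \eqref{Weq}, up to harmless terms, $(\pd_t-\Delta)U$ equals $(-J,0)$, where
\[
J=\sum_{k,l}\Big((g_k\cdot\nb'g_l)\,z_kz_l+a_kg_l\,(\mu_k-\la_k)\,\pd_yz_l\Big).
\]

We turn to $U\cdot\nb U$. The term $Y\cdot\nb Y$ is a gradient, and no other term contains two factors $\la$. The only coefficients that are not in $\cO(0)+\sum\la_k\cO(0)$ are $Z'$, $\nb'Z'$, $\pd_yZ_n$, $\pd_yA\in\cO(1)$ and $\pd_yZ'\in\cO(2)$. Thus all terms are harmless except $Z'\cdot\nb'Z'$ and $U_n\pd_yZ'$. The former is the first part of $J$. In the latter write
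\[
U_n=\sum_ka_k(\mu_k-\la_k)+\sum_k\la_k(b_{k,n}+a_k)+A_n .
\]
Since $\|b_{k,n}+a_k\|_{H^s}\le C\vr$ and $A_n\in\cO(-1)$, the last two terms give harmless products. The first gives the second part of $J$. So $J$ cancels and \eqref{res} follows.

Finally, every object above is a sum of bounded multilinear expressions in the components of $\bB$. This gives the Lipschitz bounds.
\end{proof}

\section{Navier--Stokes flows}\label{S4}

We look for $u=U+w$, where $w$ vanishes on $\Si$ and
\begin{equation}\label{weq}
\pd_tw-\Delta w+U\cdot\nb w+w\cdot\nb U+w\cdot\nb w+\nb p=-\cR,\qquad\dv w=0 .
\end{equation}
We write $U\cdot\nb w+w\cdot\nb U=\cC w+\cB_1w+\cB_2w$, where
\[
\cC w=Z'\cdot\nb'w+(w_n\pd_yZ',0),\qquad \cB_2w=Y\cdot\nb w+w\cdot\nb Y .
\]
The rest, $\cB_1w$, has the form $\cO(0)\nb w+\cO(1)w$. We multiply $\cR$ and the coefficients of these operators by a smooth function of $t$ with values in $[0,1]$, equal to $1$ on $[-1,1]$ and supported in $(-2,2)$, and keep the same notation.

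The operator $\cC$ is critical. To control it we need one more property of the signal. For $N\ge1$ and a layer $z$, define
\[
Q_N[z](t)=N^2\int_0^{1/N}\Big(y^2|\pd_yz|-(Ny)^{-1/2}\Big)_+^2\,\frac{dy}y+\int_{1/N}^\infty\Big(y|\pd_yz|^2+y^3|\pd_y^2z|^2\Big)dy .
\]
Let $C_*\ge1$ be the absolute constant of Lemma \ref{conc} below. We say that a smooth lift is \emph{$\K$-admissible} if $\|\bB\|\le\K$ and, for all $k$, all $N=2^j\ge1$ and all $t_1<t_2\le2$,
\begin{equation}\label{adm}
\int_{t_1}^{t_2}Q_N[z_k]\,dt\le C_*\big(N^2(t_2-t_1)+\log N\big)+\K .
\end{equation}
We fix $\sigma_*$ by $288\,\sigma_*^2C_*=1/8$; note that $6\sigma_*\le1/8$. Below, $C$ may depend on $\K$, $g_k$, $u_0$ and $s$, but not on $\ka$.

\begin{lem}\label{critical}
Let $\sigma\le\sigma_*$, $s\ge0$, and let $\bB$ be $\K$-admissible. There is $\ka_0$, depending only on $\K,g_k,s$, such that the following holds for $\ka\ge\ka_0$. For each $f\in E_*^{s+1/4}$ supported in $t\ge0$, the equation
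\[
(\pd_t+\ka-\Delta+\cC)v=f
\]
has a unique solution $v\in E^s$ supported in $t\ge0$, and $\|v\|_{E^s}\le C\|f\|_{E_*^{s+1/4}}$.
\end{lem}

\begin{proof}
{\bf Step 1}. Mapping properties.

By Hardy's inequality and $\pd_yv_n=-\dv v'$,
\[
\|\vr^{-17/16}v_n\|_s\le C\|\vr^{-1/16}\pd_yv_n\|_s+C\|v_n\|_s\le C\|\vr^{-1/16}v\|_{s+1}.
\]
Since $Z'\in\cO(1)$ and $\pd_yZ'\in\cO(2)$, we get $\|\vr\,\cC v\|_s\le C\|\vr^{-1/16}v\|_{s+1}$. Hence by \eqref{hardy},
\begin{equation}\label{Cmap}
\|\cC v\|_{X^s_*}\le C\|\vr\,\cC v\|_s\le C\|v\|_{X^{s+1/16}} .
\end{equation}
Let $\Delta_j$, $j\ge0$, be inhomogeneous Littlewood--Paley projections in $x'$. The commutator of $\Delta_j$ with $g_k$ gains one derivative. So the same computation gives
\begin{equation}\label{comm}
\sum_j4^{j(s+1/16)}\|\vr\,[\Delta_j,\cC]v\|_0^2\le C\|\vr^{-1/16}v\|^2_{s+1/16}\le C\ka^{-7/8}\|v\|_{X^s}^2 .
\end{equation}

{\bf Step 2}. The quadratic form on one block.

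In this step and the next, $\|\cdot\|$ is the norm of $L^2(\R^n_+)$ at a fixed time. Let $|h|^2=\|\nb h\|^2+\ka\|h\|^2$, and let $|\cdot|_*$ be the dual norm on solenoidal fields in $H^1_0$. Let $h=\Delta_jv$ and $N=2^j$. The tangential frequencies of $h$ are at most $2N$, and $|h|^2\ge\frac14N^2\|h\|^2$.

From $h_n=-\int_0^y\dv h'$ we obtain
\[
\|h_n(y)\|^2_{L^2(\Si)}\le4N^2\min\big(y\|h\|^2,\ y^3\|\pd_yh\|^2\big).
\]
For $y\le1/N$ we use
\[
y^4|\pd_yz|^2\le\frac2{Ny}+2\Big(y^2|\pd_yz|-(Ny)^{-1/2}\Big)_+^2,
\]
with the second bound on $h_n$ for the first term and the first bound for the second term. For $y\ge1/N$ we use $y^2|\pd_yz|^2\le3\int_{1/N}^\infty(y|\pd_yz|^2+y^3|\pd_y^2z|^2)dy$. The result is
\[
\|y\,\pd_yz\,h_n\|^2\le8\|\pd_yh\|^2+8Q_N[z]\,\|h\|^2 .
\]
Let $Q=\one_{t<2}\,\sigma^{-1}\sum_k\|g_k\|_{L^\infty}Q_N[z_k]$, which again satisfies \eqref{adm}. Since $\|h/y\|\le2\|\pd_yh\|$,
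\[
\Big|\int h_n\,\pd_yZ'\cdot h'\Big|\le6\sigma\|\pd_yh\|\Big(\|\pd_yh\|+Q^{1/2}\|h\|\Big)\le\tfrac3{16}|h|^2+144\sigma^2Q\|h\|^2 .
\]
The other part of the form is
\[
\int(Z'\cdot\nb'h)\cdot h=-\tfrac12\int(\dv Z')\,h\cdot h .
\]
Its modulus is at most $C\|h/\vr\|\,\|\vr^{-1/16}h\|\le C\ka^{-15/32}|h|^2$. So for large $\ka$,
\begin{equation}\label{form}
|(\cC h,h)|\le\tfrac14|h|^2+144\sigma^2Q\|h\|^2 .
\end{equation}

{\bf Step 3}. Sources in $X_*$.

Let $f\in X_*^{s+1/16}$ be supported in $t\ge0$. The coefficients of $\cC$ are smooth and compactly supported in time, so the energy method gives a unique solution $v\in X^s$ supported in $t\ge0$. We need a bound that depends only on $\K$.

The block $h=\Delta_jv$ solves the same equation with the source $f_j=\Delta_jf-[\Delta_j,\cC]v$. By \eqref{form},
\[
\frac d{dt}\|h\|^2+\tfrac12|h|^2\le\alpha(t)\|h\|^2+2|f_j|_*^2,\qquad \alpha=288\sigma^2Q-\tfrac18N^2 .
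\]
By \eqref{adm} and the choice of $\sigma_*$, we have $\int_{t_1}^{t_2}\alpha\le\frac18\log N+\K$ for all $t_1<t_2$. Therefore the weight
\[
\omega(t)=\sup_{t'\ge t}\exp\int_t^{t'}\alpha
\]
satisfies $1\le\omega\le e^\K N^{1/8}$. Since $\omega(t)\exp\int_0^t\alpha$ is nonincreasing, $\omega'\le-\alpha\omega$. Multiplying the energy inequality by $\omega$ and integrating, we get
\[
\int|h|^2dt\le4e^\K N^{1/8}\int|f_j|^2_*\,dt .
\]
Multiply by $N^{2s}$, sum over $j$, and use $|F|_*\le C\|\vr F\|$ and \eqref{comm}. For large $\ka$ the commutator is absorbed, and
\begin{equation}\label{Xest}
\|v\|_{X^s}\le C\|f\|_{X_*^{s+1/16}} .
\end{equation}

{\bf Step 4}. Sources in $E_*$.

Let $v^0\in E^{s+1/4}$ be the solution given by Lemma \ref{stokes}. By \eqref{Cmap}, $\cC v^0\in X_*^{s+3/16}$. Step 3 gives a solution $v^1\in X^{s+1/8}$ with source $-\cC v^0$. Then $\cC v^1\in X_*^{s+1/16}$, and Lemma \ref{stokes} shows that $v^1\in E^s$. So $v=v^0+v^1$ has the stated bound. Uniqueness follows from Step 3.
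\end{proof}

All remaining terms recover the quarter derivative lost in Lemma \ref{critical}.

\begin{lem}\label{lower}
Let $\|\bB\|\le\K$ and $s\ge2$. Then
\begin{align}
\|\cB_1v\|_{E_*^{s+1/4}}+\|\cB_2v\|_{E_*^{s+1/4}}&\le C\ka^{-1/8}\|v\|_{E^s},\label{l1}\\
\|v\otimes\tilde v\|_{s+1/4}&\le C\ka^{-1/8}\|v\|_{E^s}\|\tilde v\|_{E^s},\label{l2}\\
\|e^{-\ka t}\one_{t>0}\cR\|_{E_*^{s+1/4}}&\le C.\label{l3}
\end{align}
\end{lem}

\begin{proof}
Let $\|v\|_{E^s}=1$, and let $\phi$ be a test field with $\|\phi\|_{E^{-s-1/4}}=1$.

By \eqref{hardy}, $\|\vr^{1/16}\cB_1v\|_s\le C$ and $\|\vr^{-1/16}\phi\|_{-s}\le C\ka^{-1/8}$. This gives \eqref{l1} for $\cB_1$.

For $\cB_2$, take inhomogeneous decompositions $v=\sum_{i\ge0}v^i$ and $\phi=\sum_{j\ge0}\phi^j$ into time frequencies $4^i$ and $4^j$. Then
\[
\|v^i\|_{s+1/4}\le C(2^i+\sqrt\ka)^{-3/4},\qquad\|\phi^j\|_{-s}\le C(2^j+\sqrt\ka)^{-3/4}.
\]
Consider the function of time
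\[
\Phi_{ij}=\int_{\R^n_+}(b_k\cdot\nb v^i+v^i\cdot\nb b_k)\cdot\phi^j\,dx,\qquad m=\max(i,j).
\]
If $i<j$ we estimate it directly. If $i\ge j$ we first move the derivative from $v^i$ to $\phi^j$. In both cases
\[
\|\Phi_{ij}\|_{L^1_t}\le C(2^m+\sqrt\ka)^{-3/4}\le C2^{-m/2}\ka^{-1/8}.
\]
The time frequencies of $\Phi_{ij}$ are at most $C4^m$, and the corresponding part of $\la_k\in C^{-\eta}$ is bounded by $C4^{\eta m}$. Summing over $i,j$ proves \eqref{l1}.

For \eqref{l2} we use the tame product estimate in $H^{s+1/4}(\Si)$ and the embedding $H^{1/4}_t\subset L^4_t$. With \eqref{trace}, the latter gives
\[
\|\tilde v\|_{L^\infty_yL^4_tH^s}\le C\|\tilde v\|_{E^s},\qquad
\|v\|_{L^2_yL^4_tH^{s+1/4}}\le C\|\M^{3/4}v\|_s\le C\ka^{-1/8}\|v\|_{E^s}.
\]
These bounds, and the same bounds with $v$ and $\tilde v$ exchanged, imply \eqref{l2}.

Finally, multiplication maps $C^{-\eta}\times C^{2\eta}$ to $C^{-\eta}$. So by \eqref{res}, the function
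\[
y\mapsto\vr^{3/4}\|\cR(y)\|_{H_t^{-1/8}H^{s+1/4}}
\]
is bounded in $L^2(0,\infty)$. The factor $e^{-\ka t}\one_{t>0}$ is an average of indicator functions of intervals, hence a multiplier on $H_t^{-1/8}$ uniformly in $\ka$. As $\|\vr^{-3/4}\M^{1/4}\phi\|_{-s-1/4}\le C$ by \eqref{hardy}, we obtain \eqref{l3}.
\end{proof}

\begin{prop}\label{fixed}
Let $\sigma\le\sigma_*$, $u_0$ be as in Theorem \ref{th1}, and $\K<\infty$. There is $\ka\ge1$ with the following property. For every $\K$-admissible lift, the strong solution of \eqref{NS} with boundary value \eqref{BCg} exists on $[0,1/\ka]$. It equals $U+e^{\ka t}h$ there, with $\|h\|_{E^3}\le C$. For two such lifts,
\begin{equation}\label{lip}
\|h-\tilde h\|_{E^2}\le C\|\bB-\tilde\bB\| .
\end{equation}
\end{prop}

\begin{proof}
Let $\mathcal G$ be the solution operator of Lemma \ref{critical}. We solve
\begin{equation}\label{fp}
h=-\mathcal G\Big(e^{-\ka t}\one_{t>0}\cR+\cB_1h+\cB_2h+e^{\ka t}\one_{0<t<1/\ka}\dv(h\otimes h)\Big)
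\end{equation}
among fields in $E^3$ supported in $t\ge0$. By Lemmas \ref{critical} and \ref{lower}, the right side has norm at most
\[
C_1+C\ka^{-1/8}\big(\|h\|_{E^3}+\|h\|_{E^3}^2\big),
\]
and differences obey the corresponding bound. For large $\ka$ it is therefore a contraction on the ball of radius $2C_1$.

The field $w=e^{\ka t}h$ solves \eqref{weq} on $(0,1/\ka)$ with zero initial value. Here $U$ is smooth, $w\otimes w\in L^2_{t,x}$, and $w\in L^2_tH^1_0\cap L^2_tL^\infty_x$. So $w$ is an energy solution in Serrin's class, and $U+w$ is the strong solution; see \cite[Chapter V]{Sohr}.

For \eqref{lip}, subtract the two differential equations and apply $\mathcal G$ with $s=2$. The terms containing $h-\tilde h$ are absorbed if $\ka$ is large. The other terms contain a difference of coefficients or of residuals. By Proposition \ref{profile} and the proof of Lemma \ref{lower}, they are bounded by $C\|\bB-\tilde\bB\|$. This includes the critical term, since \eqref{Cmap} gives
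\[
\|(\cC-\tilde\cC)\tilde h\|_{X_*^{9/4}}\le C\|\bB-\tilde\bB\|\,\|\tilde h\|_{E^3}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
Let $\bB^\e$ be the lift of $(B^\e,\chi)$ with $\chi=c_\e\Theta_\e$, so that \eqref{BCg} is \eqref{BCe}. By Lemma \ref{wick}, $\bB^\e$ converges in probability to a limit $\bB$ that does not depend on $\rho$. By Lemma \ref{conc}, \eqref{adm} holds for all $\e$ and $\rho$ with one random constant $\K_0$.

Let $\K$ be the least integer above $\K_0+\|\bB\|+1$, and let $T=1/\ka$ be given by Proposition \ref{fixed}. The lift $\bB^\e$ is $\K$-admissible whenever $\|\bB^\e-\bB\|\le1$, and this event has probability tending to $1$.

Along a subsequence, $\bB^\e\to\bB$ almost surely. By \eqref{lip}, $h^\e$ then has a limit $h$ in $E^2$. Using \eqref{lip} again, $\|h^\e-h\|_{E^2}\le C\|\bB^\e-\bB\|$ whenever $\|\bB^\e-\bB\|\le1$, for every $\e$ and every $\rho$. By Proposition \ref{profile}, $Z^\e$ and $A^\e$ converge as well. This proves \eqref{conv} with $v=Z+A+e^{\ka t}h$.

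The fields $v^\e=u^\e-Y^\e$ satisfy \eqref{limit} with $Y^\e$ in place of $Y$, because $\pd_tY^\e-\Delta Y^\e+Y^\e\cdot\nb Y^\e$ is a gradient. They converge locally in $H^{3\eta/2}_tL^2_x$, while $\la^\e\to\la$ in $C^{-\eta}$. Multiplication is continuous from this pair of spaces to distributions, so we may pass to the limit.
\end{proof}

\begin{proof}[Proof of Proposition \ref{th2}]
Choose $0<\theta\le1$ with $\theta\sigma\le\sigma_*$. We apply Proposition \ref{fixed} with the fields $\theta g_k$, for which $G$ becomes $\theta^2G$. The given boundary value corresponds to the signals $r_\e B^\e$ and $\chi=0$, where $r_\e=\theta^{-1}c_\e^{-1/2}\to0$. Their lift is
\[
\big(r_\e B^\e,\ r_\e^2\BB^\e,\ r_\e^2\Up^\e_{kl}+\theta^{-2}\delta_{kl}\Theta_\e\big),
\]
with $\BB^\e$, $\Up^\e$ as in the previous proof. By Lemma \ref{wick} it converges in probability to $(0,0,\theta^{-2}\delta_{kl}\one_{t>0})$. Since $Q_N[rz]\le r^2Q_N[z]$ for $0\le r\le1$, it is admissible with a deterministic $\K$, with probability tending to $1$.

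The lifts of the signals $B=0$ and $\chi=-\theta^{-2}\Theta_\e$ have the same limit, and their boundary value is $(-\Theta_\e G,0)$. By Proposition \ref{profile} and \eqref{lip}, the two families of solutions have the same limit. In this limit $Z=Y=0$, and $q^2_{kl}=2q^1_{kl}=-\theta^{-2}\delta_{kl}P[\one_{t>0}]$. So the limit is a solution in $L^2_tH^1\cap L^2_tL^\infty$ with boundary value $(-G,0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th3}]
The interval $(-\infty,2]$ in Sections \ref{S2} and \ref{S3} may be replaced by $(-\infty,T]$. Fix $H'$ with $1/2<H'<\min(H,3/4)$, and let $\gamma=2H'-1$. Then $B^\e\to B$ in $C^{H'}$ and $\la^\e\to\la$ in $C^{H'-1/2}$. The integrals $\BB^\e$ converge by Young's estimate. Hence the lifts with $\chi=0$ converge. Define $U^\e$ by \eqref{U} without the term $u_0$, and let $U$ be the limit.

Now $\la$ and $\mu$ are bounded functions. Lemma \ref{cal} and Proposition \ref{profile} give
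\[
|U|\le C\vr^{\gamma-1},\qquad|\nb U|\le C\vr^{\gamma-2},\qquad\sup_t\|\vr\,\cR\|_{L^2(\R^2_+)}\le C,
\]
and $U^\e\to U$, $\cR^\e\to\cR$ in these weighted norms. By Hardy's inequality, the operators $U\cdot\nb w$ and $w\cdot\nb U$ are bounded from $H^1_0$ to $H^{-1}$, and $\cR\in L^\infty_tH^{-1}$. The first operator is skew, by density of $C_c^\infty$ in $H^1_0$. The second satisfies
\[
|(w\cdot\nb U,w)|\le C\|\vr^{\gamma/2-1}w\|_{L^2}^2\le\tfrac14\|\nb w\|_{L^2}^2+C\|w\|_{L^2}^2 .
\]
The Galerkin method and Ladyzhenskaya's inequality then give a unique solution of \eqref{weq} in $C([0,T];L^2)\cap L^2(0,T;H^1_0)$ with $w(0)=u_0$. The same applies to $w^\e=u^\e-U^\e$.

In the equation for $w^\e-w$, the source is
\[
\cR-\cR^\e+(U-U^\e)\cdot\nb w+w\cdot\nb(U-U^\e),
\]
which tends to zero in $L^2_tH^{-1}$. The energy estimate for the difference and Gronwall's lemma finish the proof.
\end{proof}

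\section{Appendix A.\ Estimates of the noise}\label{S5}
\renewcommand{\theequation}{A.\arabic{equation}}
\renewcommand{\thethm}{A.\arabic{thm}}

In this appendix $B$ is the Brownian motion of Theorem \ref{th1}.

\begin{lem}\label{conc}
There are an absolute constant $C_*$ and an almost surely finite $\K_0$ such that \eqref{adm}, with $\K=\K_0$, holds for $z_k=P[\dot B_k^\e]$, for all $\e$ and all $\rho$.
\end{lem}

\begin{proof}
The functional $Q_N$ is convex, and $P[\dot B_k^\e]$ is an average of delayed copies of $z=P[\dot B_k]$. By Jensen's inequality it suffices to treat $z$. Fix an interval $J\subset[0,2]$ and let $\Phi=(\int_JQ_N[z]\,dt)^{1/2}$. All constants below are absolute.

By the It\^o isometry and scaling, $\E|\pd_y^jz|^2\le Cy^{-2-2j}$. For $\zeta=y^2|\pd_yz|$ we have
\[
\E\big(\zeta-(Ny)^{-1/2}\big)_+^2\le Ny\,\E\zeta^4\le CNy .
\]
Hence $\E\Phi^2\le CN^2|J|$.

Next, $\Phi$ is Lipschitz in the Cameron--Martin norm. Indeed, if $\dot B_k$ is changed by $f\in L^2(\R)$, then by the triangle inequality and Plancherel's theorem $\Phi$ changes by at most $\|f\|_{L^2}\sup_\tau\ell(\tau)^{1/2}$, where
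\[
\ell(\tau)=N^2\int_0^{1/N}y^3|\tau|e^{-y\sqrt{2|\tau|}}dy+\int_0^\infty\big(y|\tau|+y^3\tau^2\big)e^{-y\sqrt{2|\tau|}}dy\le C .
\]
The Gaussian concentration inequality \cite[Chapter 4]{Led} says that such a functional exceeds its mean by $r$ with probability at most $e^{-r^2/C}$. Therefore, for a suitable absolute $C_*$,
\[
\mathbb P\Big(\Phi^2>C_*\big(N^2|J|+\log N\big)\Big)\le N^{-6}.
\]
There are $O(N^4)$ intervals $J\subset[0,2]$ with endpoints in $N^{-2}\mathbb Z$. By the Borel--Cantelli lemma, almost surely the bound holds for all of them when the dyadic number $N$ is large. Any interval lies in one of these, whose length is larger by at most $2N^{-2}$. This error and the finitely many remaining $N$ are absorbed in $\K_0$.
\end{proof}

\begin{lem}\label{wick}
The lifts $\bB^\e$ of $(B^\e,c_\e\Theta_\e)$ converge in probability in the norm $\|\cdot\|$. The limit does not depend on $\rho$.
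\end{lem}

\begin{proof}
The argument is standard. Each component is a deterministic term plus an element of the first or second Wiener chaos, so all its moments are controlled by the second. By Kolmogorov's criterion, in its versions for distributions and for iterated integrals \cite[Theorem 3.1]{FH}, uniform second moment bounds at each scale give uniform bounds with $\eta/2$ in place of $\eta$. By interpolation, it is then enough to check convergence in $L^2(\mathbb P)$ at fixed times or against fixed test functions.

The component $B^\e$ is clear, and $\BB^\e_{kk}(t,s)=\frac12(B_k^\e(s)-B^\e_k(t))^2$. For $k\ne l$, let $F^\e$ be $B^\e_k-B^\e_k(t)$, restricted to the interval between $s$ and $t$. Then
\[
\BB^\e_{kl}(t,s)=\pm\int\big(\rho_\e(-\cdot)*F^\e\big)\,dB_l .
\]
By independence, its second moment is at most $\E\|F^\e\|_{L^2}^2\le|t-s|^2$, and it converges to the corresponding Wiener integral.

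Let $K_\e=\rho_\e*K$. Then $0\le K_\e(t)\le Ct^{-1/2}$ and $\la^\e_k(t)=\int_0^tK_\e(t-r)\,dB_k(r)$. Hence, for any two mollifications,
\[
|\E\la_k^\e(t)\la_k^{\e'}(s)|\le C(1+|\log|t-s||),
\]
and for $t\ne s$ these covariances converge to a limit that does not depend on the mollifiers. By Wick's formula, the covariances of $\la^\e_k\la^\e_l-\E\la_k^\e\la_l^\e$ are $O(1+\log^2|t-s|)$. This gives the bound at each scale. Dominated convergence shows that these centred products are Cauchy in $L^2(\mathbb P)$ against each test function, with a common limit for all $\rho$.

It remains to treat the mean. We have $\E\la^\e_k\la^\e_l=\delta_{kl}\int_0^tK_\e^2$, and for $t>0$
\[
\int_0^tK_\e^2-c_\e\Theta_\e(t)\longrightarrow\frac1\pi\log t .
\]
The left side is bounded by $C(1+|\log t|)$. So it converges in $L^p(0,2)$ for every finite $p$, and hence in $C^{-\eta}$.
\end{proof}

\begin{thebibliography}{99}\small

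\bibitem{ABL} A. Agresti, A. Blessing and E. Luongo, Global well-posedness of 2D Navier--Stokes with Dirichlet boundary fractional noise, arXiv preprint (2024).

\bibitem{AL} A. Agresti and E. Luongo, Global well-posedness and interior regularity of 2D Navier--Stokes equations with stochastic boundary conditions, Math. Ann. 390 (2024).

\bibitem{AB} E. Al\`os and S. Bonaccorsi, Stochastic partial differential equations with Dirichlet white-noise boundary conditions, Ann. Inst. H. Poincar\'e Probab. Statist. 38 (2002).

\bibitem{DD} G. Da Prato and A. Debussche, Two-dimensional Navier--Stokes equations driven by a space-time white noise, J. Funct. Anal. 196 (2002).

\bibitem{DZ} G. Da Prato and J. Zabczyk, Evolution equations with white-noise boundary conditions, Stochastics Stochastics Rep. 42 (1993).

\bibitem{FJP} W.-T. Fan, M. Jolly and A. Pakzad, Three-dimensional shear driven turbulence with noise at the boundary, Nonlinearity 34 (2021).

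\bibitem{FH} P. Friz and M. Hairer, \emph{A Course on Rough Paths}, 2nd ed., Springer, 2020.

\bibitem{GH} M. Gerencs\'er and M. Hairer, Boundary renormalisation of SPDEs, Comm. Partial Differential Equations 47 (2022).

\bibitem{GP} B. Goldys and S. Peszat, Linear parabolic equation with Dirichlet white noise boundary conditions, J. Differential Equations 362 (2023).

\bibitem{HLZZ} F. Huang, Z. Liu, P. Zhang and Y. Zhuo, Global controllability of the Navier--Stokes equations with a scalar control, arXiv:2612.48905.

\bibitem{Kang} K. Kang, Unbounded normal derivative for the Stokes system near boundary, Math. Ann. 331 (2005).

\bibitem{KLLT} K. Kang, B. Lai, C.-C. Lai and T.-P. Tsai, Finite energy Navier--Stokes flows with unbounded gradients induced by localized flux in the half-space, Trans. Amer. Math. Soc. 375 (2022).

\bibitem{Kap} S. Kaplan, Abstract boundary value problems for linear parabolic equations, Ann. Scuola Norm. Sup. Pisa 20 (1966).

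\bibitem{Led} M. Ledoux, Isoperimetry and Gaussian analysis, in Lecture Notes in Math. 1648, Springer, 1996.

\bibitem{LLWZ} J. Liao, Q. L\"u, Y. Wang and P. Zhang, Small time global controllability of Navier--Stokes equations, arXiv:2612.24492.

\bibitem{Ray} Lord Rayleigh, On the circulation of air observed in Kundt's tubes, and on some allied acoustical problems, Philos. Trans. Roy. Soc. London 175 (1884).

\bibitem{Sohr} H. Sohr, \emph{The Navier--Stokes Equations: An Elementary Functional Analytic Approach}, Birkh\"auser, 2001.

\end{thebibliography}

\end{document}
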